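\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\xx{\mathbf x}
\newcommand\HH{\mathsf H}
\newcommand\sa{\mathsf a}
\newcommand\sh{\mathsf h}

\begin{document}

\title[A continuum of entropy solutions]{A continuum of entropy solutions from smooth data\\ for isothermal relativistic fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}{\small
LeFloch and Yamazaki proved that the one-dimensional relativistic Euler equations with a linear pressure law have at least one entropy solution for every tame initial datum. We show that a dense set of these data have a continuum of such solutions, so that their theorem cannot be strengthened to well-posedness. The data can be taken smooth and compactly supported. The solutions then coincide and remain smooth up to a positive time, and separate when two Lax shocks are born. This holds whenever the ratio $\eps$ of the sound speed to the light speed satisfies $\eps^2<(\sqrt5-1)/2$. For $\eps^2<1/2$, uniqueness also fails away from the vacuum and the light speed, for data that are smooth except at one point. Both ranges contain the radiation fluid, and all convex entropy inequalities hold at the shocks. The proof rests on an acoustic instability of a layer of fluid which is alternately compressed and expanded between two strong shocks.}

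\section{Introduction and main results}

\subsection{Purpose of this paper}

A plane-symmetric relativistic fluid whose pressure is proportional to its density is one of the few compressible models with an existence theory for large data. Smoller and Temple (1993), following Nishida (1968), treated data of bounded variation away from the vacuum. LeFloch and Yamazaki (2007) used compensated compactness to reach the much larger class of \emph{tame} data, which may contain vacuum states and velocities close to that of light. For other pressure laws, see Chen and Schrecker (2022). Compactness arguments do not say how many solutions there are, and the natural strengthening of the LeFloch--Yamazaki theorem would be that there is exactly one.

Several results point in that direction. Colombo and Risebro (1998) proved continuous dependence for isothermal flows with large total variation. Chen and Li (2004) proved uniqueness of relativistic Riemann solutions, possibly with vacuum, among bounded solutions of locally bounded variation. Chen, Krupa, and Vasseur (2022) showed that solutions of small variation are unique among bounded entropy solutions with strong traces. Classes of data with infinite variation were treated by Bressan, Marconi, and Vaidya (2025), Chen, Faile, and Krupa (2025), and Cheng, Faile, and Krupa (2026). In the opposite direction, convex integration has recently been carried out in one space dimension, for special systems or with a single entropy inequality; see Chen, Vasseur, and Yu (2024), Krupa (2026), and the preprint arXiv:2612.47080.

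We prove here that tame entropy solutions are not unique, even for smooth data. Our solutions obey the whole family of entropy inequalities required by LeFloch and Yamazaki. Near the time at which they separate, they are Lipschitz continuous apart from two ordinary shock waves and the point where these are born.

\subsection{Equations and statements}

With the sound speed normalized to $1$ and the light speed equal to $1/\eps$, where $0<\eps<1$, the density $\rho$ and the velocity $v$ satisfy
\begin{equation}\label{euler}
\begin{aligned}
&\del_t\Big(\frac{1+\eps^4v^2}{1-\eps^2v^2}\,\rho\Big)+\del_x\Big(\frac{1+\eps^2}{1-\eps^2v^2}\,\rho v\Big)=0,\\
&\del_t\Big(\frac{1+\eps^2}{1-\eps^2v^2}\,\rho v\Big)+\del_x\Big(\frac{1+v^2}{1-\eps^2v^2}\,\rho\Big)=0.
\end{aligned}
\end{equation}
The radiation fluid corresponds to $\eps^2=1/3$. Put $\eps'=2\eps/(1+\eps^2)$.

\begin{definition}[Tame solutions, after LeFloch and Yamazaki]
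The {\rm tame regions} are the sets $\{0\le\rho\le M,\ 1-\eps|v|\ge(\rho/M)^{\eps'}\}$ with $M>0$. A measurable pair $(\rho,v)$ is {\rm tame} if it takes its values in one of them. An entropy pair $(\mathcal U,\mathcal F)$ is {\rm weak} if it tends to zero with $\rho$ in each tame region. A {\rm tame entropy solution} with datum $(\rho_0,v_0)$ is a tame pair on $\RR_+\times\RR$ such that
$$
\iint\big(\mathcal U(\rho,v)\,\del_t\zeta+\mathcal F(\rho,v)\,\del_x\zeta\big)\,dxdt+\int\mathcal U(\rho_0,v_0)\,\zeta(0,\cdot)\,dx\ge0
$$
for all test functions $\zeta\ge0$ and all smooth convex weak entropy pairs.
\end{definition}

The theorem of LeFloch and Yamazaki (2007) states that every tame datum has a tame entropy solution. Our main result is the following.

\begin{theorem}[Smooth data]\label{thmS}
Let $0<\eps^2<(\sqrt5-1)/2$. There are a tame datum with $\rho_0,v_0\in C_c^\infty(\RR)$, a time $T>1$, and a continuum of tame entropy solutions with this datum, whose conservative variables
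\begin{enumerate}
\item coincide and are of class $C^\infty$ on $[0,1]\times\RR$;
\item are locally Lipschitz continuous on $(1,T)\times\RR$, except along two Lax shocks issuing from the point $(1,0)$;
\item are pairwise distinct on $(1,T)\times\RR$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Density]\label{dense}
Let $0<\eps^2<(\sqrt5-1)/2$. Every tame datum can be modified on any given interval, without leaving its tame region, so that it has a continuum of tame entropy solutions. A smooth datum remains smooth under this modification.
\end{corollary}

The datum in Theorem~\ref{thmS} consists of two pulses of fluid, surrounded by vacuum, whose edges travel at the speed of light. In a smaller range of $\eps$ neither of these degeneracies is needed.

\begin{theorem}[Data away from the vacuum]\label{thmB}
Let $0<\eps^2<1/2$. There is a datum, smooth for $x\ne0$ and locally constant for large $|x|$, which has a continuum of tame entropy solutions. For the datum and for each solution, $\rho$ and $1-\eps|v|$ are bounded away from zero. For some $T>0$, the solutions are pairwise distinct on $(0,T)\times\RR$, and are locally Lipschitz continuous there except along two Lax shocks issuing from the origin.
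\end{theorem}

At small positive times, the profiles of these solutions are piecewise Lipschitz continuous, and they converge in $L^1$ to the common datum. Hence the evolution of piecewise Lipschitz data has no $L^1_{\rm loc}$-continuous extension to tame data.

The two thresholds on $\eps$ come from the construction, and we do not claim that they are optimal. Uniqueness for $\eps^2\ge(\sqrt5-1)/2$ is not decided here.

\subsection{Main ideas for the proof}

Deriving non-uniqueness from an instability which acts at all scales is the strategy of Jia and \v Sver\'ak (2015), Vishik (2018), and Albritton, Bru\'e, and Colombo (2022) for incompressible fluids. Here the unstable flow is built as follows.
\begin{itemize}
\item {\sl A layer between two shocks.} We first design a mirror-symmetric flow between two outgoing shocks, and only afterwards the flow that runs into them. When the shocks are very strong, the latter is ultra-relativistic, and time dilation lets us trace it back to the initial line.
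\item {\sl Characteristic coordinates.} The geometry of the layer and its infinitesimal perturbations obey two linear systems governed by one free function. This is a form of the classical hodograph linearization (Khalatnikov, 1954).
\item {\sl Compression and expansion.} Increasing the density by a large factor $D$ amplifies relative perturbations by about $D^\theta$, where $\theta=(1-\eps^2)/(1+\eps^2)$, as in the time reversal of the flow of Bjorken (1983). Decreasing it by the same factor damps them by about $D^{(1-\theta)/2}$. A cycle which restores the density therefore yields a gain if $\eps^2<1/2$. A cycle which only restores the size of the layer yields a gain in the range of Theorem~\ref{thmS}. A sign argument shows that the gain is passed from one cycle to the next.
\item {\sl Nonlinear instability.} We let infinitely many cycles accumulate at one point of spacetime. An invariant cone of perturbations then produces solutions which branch off at that point.
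\end{itemize}

\section{Basic properties of the model}

\subsection{Null coordinates and shock waves}

From now on we replace $x$ by $\eps x$, so that the light speed is $1$. Set
$$
\eps v=\tanh\phi,\qquad r=\frac{1-\eps}{1+\eps},\qquad \gamma=\frac1\theta=\frac{1+\eps^2}{1-\eps^2},\qquad s=\eps'\gamma .
$$
Then $\gamma-s=r$ and $\gamma+s=1/r$. The system \eqref{euler} is equivalent to
$$
\del_t\big(\rho(e^{\pm2\phi}+\theta)\big)\pm\del_x\big(\rho(e^{\pm2\phi}-\theta)\big)=0 .
$$
In the null coordinates $\xx=(X,Y)=(t+x,t-x)$, this says that there is a potential $\Pi=(Q,P)$ with
\begin{equation}\label{pot}
d\Pi=\HH\,d\xx,\qquad \HH=\rho\begin{pmatrix}e^{-2\phi}&-\theta\\-\theta&e^{2\phi}\end{pmatrix}.
\end{equation}
The equations are invariant under translations, dilations, Lorentz boosts, the reflection $(x,\phi)\mapsto(-x,-\phi)$, and multiplication of $\rho$ by a positive constant.

The characteristic directions and the Riemann invariants are
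$$
e_1=\rho^{-1/2}(re^\phi,e^{-\phi}),\qquad e_2=\rho^{-1/2}(e^\phi,re^{-\phi}),\qquad w,z=\phi\pm\frac{\eps'}2\ln\rho .
$$
A Lipschitz pair with $\rho>0$ is a solution if and only if $e_2\cdot\nabla w=e_1\cdot\nabla z=0$. Since $1-|\tanh\phi|\ge e^{-2|\phi|}$, upper bounds on $w$ and $-z$ imply tameness.

\begin{lemma}[Shock waves]\label{shock}
For $\Delta>0$, define $R=R(\Delta)>\Delta$ by $\sinh\Delta=\eps'\sinh R$. The left state $(\rho,\phi)$ and the right state $(\rho e^{-2R},\phi-\Delta)$ form a Lax $2$-shock, which satisfies all convex entropy inequalities. It is tangent to $q(\Delta)e_1+e_2$, where $q(\Delta)$ increases from $0$ to $r$. As $\Delta\to\infty$, all derivatives of $R$ stay bounded and all derivatives of $q$ tend to zero.
\end{lemma}

\begin{proof}
For the jump relations we may assume $\rho=1$ and $\phi=0$. By \eqref{pot}, they state that the jump of $\HH$ annihilates the tangent to the shock. The determinant of this jump is
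$(1-\theta^2)(1-e^{-2R})^2-4e^{-2R}\sinh^2\Delta$,
which vanishes because $1-\theta^2=\eps'^2$. Define $\psi>\Delta$ by $\cosh\Delta=\theta\cosh\psi$, so that $\eps'\cosh R=\theta\sinh\psi$. The kernel has slope
$$
\frac{dY}{dX}=\frac{\theta(1-e^{-2R})}{1-e^{-2R-2\Delta}}=\frac{\theta e^\Delta}{\cosh\Delta+\eps'\cosh R}=e^{\Delta-\psi}.
$$
Since $d\psi/d\Delta=\tanh\Delta/\tanh\psi<1$, this slope increases from $r$ to $\theta=2r/(1+r^2)$. It lies strictly between $r$ and $re^{2\Delta}$ and below $1/r$, which are the Lax inequalities. Equating it with $(r+q)/(1+rq)$ defines $q$. Both $q$ and $R-\Delta$ are analytic functions of $e^{-2\Delta}$ near zero, which gives the bounds on the derivatives.

Finally, fix any left state $U_l$, written in conservative variables. Let $U_r$ be the right state and $V$ the shock speed, which decreases with $\Delta$. For a convex entropy pair,
$$
\frac d{d\Delta}\big(V[\mathcal U]-[\mathcal F]\big)=-\frac{dV}{d\Delta}\big(\mathcal U(U_l)-\mathcal U(U_r)-\nabla\mathcal U(U_r)\cdot(U_l-U_r)\big)\ge0 .
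$$
Integration from $\Delta=0$ gives the entropy inequality.
\end{proof}

\subsection{Flows between the axis and a shock}

We parametrize the right half of the layer by the strip $0\le\beta-\alpha\le1$. The side $\beta=\alpha$ will be the \emph{axis} $x=0$, and the side $\beta=\alpha+1$ will be the \emph{shock}. Given a locally Lipschitz function $f$, set $w=2sf(\alpha)$ and $z=-2sf(\beta)$, that is,
\begin{equation}\label{state}
\phi=s\big(f(\alpha)-f(\beta)\big),\qquad \ln\rho=2\gamma\big(f(\alpha)+f(\beta)\big).
\end{equation}
Direct differentiation gives
\begin{equation}\label{frame}
\del_\beta e_1=-f'(\beta)\,e_2,\qquad \del_\alpha e_2=-f'(\alpha)\,e_1 .
\end{equation}
For a coefficient $q=q(\beta)\in(0,1)$, consider the problem
\begin{equation}\label{G}
\begin{gathered}
h_\beta=-f'(\alpha)\,k,\qquad k_\alpha=-f'(\beta)\,h,\\
h=k\ \text{ on the axis},\qquad h=qk\ \text{ on the shock}.
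\end{gathered}
\end{equation}
By \eqref{frame}, a solution of \eqref{G} defines a map $\xx(\alpha,\beta)$ through
\begin{equation}\label{dx}
d\xx=h\,e_1\,d\alpha+k\,e_2\,d\beta .
\end{equation}
On the axis we have $\phi=0$ and $dX=dY$, and we normalize $x=0$ there.

Suppose that $h,k$ are positive, and locally bounded together with their inverses. Then $t_\alpha,t_\beta>0$, and along the level curves of $t$ the coordinate $x$ increases with $\beta$ at a rate which is locally bounded below. Thus $\xx$ is injective and locally bi-Lipschitz, and \eqref{state} is a locally Lipschitz solution of the Euler equations on its image. It extends by reflection across $x=0$.

Let $U_+$ be a smooth solution defined near the image of the shock side. We call $(f,h,k,\xx)$ a flow \emph{confined by} $U_+$ if, on that side, the state \eqref{state} is joined to $U_+(\xx)$ as in Lemma~\ref{shock} with some strength $\Delta(\beta)$, and $q=q(\Delta)$. We then normalize $\Pi$ to agree on the shock with a fixed potential $\Pi_+$ of $U_+$. By \eqref{pot}, $P-Q$ is constant on the axis. We call its value the \emph{energy constant} of the flow.

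\begin{lemma}[Linearized equations]\label{lin}
Consider a differentiable family of flows confined by the same $U_+$ and having the same energy constant. Let a dot denote the derivative of the family at a smooth member, and set
$$
\Psi=(\dot\Pi-\HH\dot\xx)/(8rs^2),\qquad a=e_1\cdot\Psi,\qquad b=-e_2\cdot\Psi .
$$
Then
\begin{equation}\label{A}
\begin{gathered}
a_\beta=f'(\beta)\,b,\qquad b_\alpha=f'(\alpha)\,a,\\
a=-b\ \text{ on the axis},\qquad b=qa\ \text{ on the shock}.
\end{gathered}
\end{equation}
Where the smooth member is a constant state, $a_\alpha=h\,\dot f(\alpha)$.
\end{lemma}

\begin{proof}
Since $\HH$ is a Hessian matrix, $(d\HH)\dot\xx=(\dot\xx\cdot\nabla\HH)\,d\xx$. Hence $8rs^2d\Psi=\HH'd\xx$, where $\HH'=\dot\HH-\dot\xx\cdot\nabla\HH$ has the form
$$
\HH'=\rho\begin{pmatrix}e^{-2\phi}(l-2\phi')&-\theta l\\-\theta l&e^{2\phi}(l+2\phi')\end{pmatrix}.
$$
Here $l$ and $\phi'$ are the variations of $\ln\rho$ and $\phi$ at a fixed point of spacetime. One finds
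$$
e_1\cdot\HH'e_2=0,\qquad e_1\cdot\HH'e_1=4rs\,(\phi'+\eps'l/2).
$$
The first identity gives $e_1\cdot\Psi_\beta=e_2\cdot\Psi_\alpha=0$, and \eqref{frame} yields the differential equations. The second gives the last assertion, because $\phi'+\eps'l/2=2s\dot f(\alpha)$ in a constant state.

On the axis, $\dot X=\dot Y$, $\dot P=\dot Q$, and $\phi=0$. The two components of $\Psi$ are therefore equal, and $a=-b$. On the shock, $8rs^2\Psi=(\HH_+-\HH)\dot\xx$. The symmetric matrix $\HH_+-\HH$ annihilates $qe_1+e_2$, so $qa-b=0$.
\end{proof}

\subsection{Rest phases and changes of labels}

Where $f$ and $q$ are constant, the fluid is at rest. The solutions of \eqref{G} and \eqref{A} are then given by two \emph{profiles} $\sh$ and $\sa$:
\begin{equation}\label{rest}
\begin{aligned}
&h=\sh(\alpha),&&k=\sh(\beta),&&\sh(\alpha+1)=\sh(\alpha)/q,\\
&a=\sa(\alpha),&&b=-\sa(\beta),&&\sa(\alpha+1)=-q\,\sa(\alpha).
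\end{aligned}
\end{equation}
We always extend profiles to $\RR$ by these relations.

A \emph{relabeling} is an increasing diffeomorphism $\varphi$ of $\RR$ with $\varphi(\alpha+1)=\varphi(\alpha)+1$. We apply it to both variables and transform $f,q,a,b,h\,d\alpha,k\,d\beta$ by pull-back. This changes neither the equations nor the physical flow.

Two smooth positive profiles $\sh_1,\sh_2$ with the same $q$ can always be matched. Given $\alpha_1,\alpha_2$, there are a unique $\lambda>0$ and a unique relabeling such that
\begin{equation}\label{match}
(\sh_1\circ\varphi)\,\varphi'=\lambda\,\sh_2,\qquad \varphi(\alpha_2)=\alpha_1 .
\end{equation}
They are determined by $\int_{-\infty}^{\varphi(\alpha)}\sh_1=\lambda\int_{-\infty}^\alpha\sh_2$.

\section{Amplification by compression and expansion}\label{secL}

This section concerns only the linear problems \eqref{G} and \eqref{A}.

\subsection{Constant rates}

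Put $\tau=\alpha+\beta$ and $y=\beta-\alpha\in[0,1]$.

\begin{lemma}[Growth rates]\label{rates}
Let $q\equiv r$. For large $\kappa$ there are positive numbers $\sigma_\pm,\nu_+<\kappa<\nu_-$, satisfying
$$
\sigma_\pm/\kappa\to1,\qquad \nu_+/\kappa\to1,\qquad \nu_-/\kappa\to\gamma\qquad(\kappa\to\infty),
$$
for which the following holds when $f'\equiv\pm\kappa$.
\begin{enumerate}
\item Problem \eqref{G} has a positive solution $e^{\mp\nu_\pm\tau}(h(y),k(y))$.
\item Let $E_\pm$ be the operator on $L^\infty(0,1)^2$ which advances \eqref{A} by two units of $\tau$. Then $e^{2\sigma_\pm}$ is an algebraically simple eigenvalue of $E_\pm$, and the rest of the spectrum lies in a strictly smaller disc.
\end{enumerate}
Both assertions persist for constant $q$ near $r$, with continuous dependence on $q$.
\end{lemma}

\begin{proof}
All four problems take the form
$$
A_\tau+A_y=\kappa B,\qquad B_\tau-B_y=\kappa A,
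$$
after reversing $\tau$ in the third line of the table below. A solution $e^{\sigma\tau}(A,B)$ with $\operatorname{Re}\sigma>0$ is given by
\begin{equation}\label{mode}
\begin{gathered}
A=m-\frac{m'}{\sigma+\kappa},\qquad B=m+\frac{m'}{\sigma+\kappa},\\
m''=(\sigma^2-\kappa^2)m,\qquad m'(1)+\mu(\sigma+\kappa)m(1)=0,
\end{gathered}
\end{equation}
with the following data:
$$
\begin{array}{c|c|c|c|c}
\text{problem}&f'&(A,B)&\text{at }y=0&\mu\\ \hline
\eqref{A}&+\kappa&(a,b)&m=0&\eps\\
\eqref{A}&-\kappa&(a,-b)&m'=0&1/\eps\\
\eqref{G}&+\kappa&(k,h)&m'=0&\eps\\
\eqref{G}&-\kappa&(h,k)&m'=0&-\eps
\end{array}
$$
Multiplying by $\overline m$ and integrating, we obtain
$$
\int_0^1|m'|^2+\mu(\sigma+\kappa)|m(1)|^2+(\sigma^2-\kappa^2)\int_0^1|m|^2=0 .
$$
If $\mu>0$, the imaginary part shows that $\sigma$ is real, and the identity then gives $\sigma<\kappa$. Write $\sigma=\sqrt{\kappa^2-\xi^2}$. In the first line, $m=\sin\xi y$ and $\xi\cot\xi=-\mu(\sigma+\kappa)$, with smallest root $\xi\in(\pi/2,\pi)$. In the second and third lines, $m=\cos\xi y$ and $\xi\tan\xi=\mu(\sigma+\kappa)$, with smallest root $\xi\in(0,\pi/2)$. These roots define $\sigma_+$, $\sigma_-$, and $\nu_+$.

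In the fourth line take $m=\cosh\zeta y$ with $\zeta=\sqrt{\sigma^2-\kappa^2}$. The boundary condition becomes
$$
\sqrt{\frac{\sigma-\kappa}{\sigma+\kappa}}\,\tanh\zeta=\eps .
$$
It has a unique root $\nu_->\gamma\kappa$. At this root $\zeta>s\kappa$, so $\tanh\zeta\to1$ and $\nu_-/\kappa\to\gamma$. In the last two lines $|m'|\le\eps(\sigma+\kappa)m$ on $[0,1]$, so $A,B>0$. This proves (1).

For (2), follow a characteristic through its two reflections. This expresses $E_\pm+r\,\mathrm{Id}$ by integrals of $b$ in $\beta$ and of $a$ in $\alpha$. Since $b_\alpha$ and $a_\beta$ are bounded, these integrals are Lipschitz functions of $y$. Hence $E_\pm+r\,\mathrm{Id}$ is compact, and the spectrum outside the unit disc consists of finitely many eigenvalues of finite multiplicity. On their spectral subspace the evolution is a matrix exponential. They are therefore the numbers $e^{2\sigma}$ given by \eqref{mode}, and the largest one, $e^{2\sigma_\pm}$, has a one-dimensional eigenspace.

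Let $(A_0,B_0)$ be the corresponding mode. An integration by parts shows that
\begin{equation}\label{pair}
e^{-\sigma_\pm\tau}\int_0^1(AB_0+BA_0)\,dy
\end{equation}
is constant for every solution $(A,B)$. On the mode itself it equals $2\int(m^2-m'^2/(\sigma_\pm+\kappa)^2)$, which is positive for large $\kappa$. This excludes a Jordan block, and shows that \eqref{pair} gives the spectral projection up to a factor.

The last assertion follows from the same formulas and the norm continuity of $E_\pm$ in $q$.
\end{proof}

\subsection{Blocks}

Fix a large $\kappa$. For $0<\eta<1/2$, let $\chi$ be smooth and nondecreasing, equal to $0$ for $\alpha\le-\eta$ and to $1$ for $\alpha\ge\eta$. A \emph{compression block} (sign $+$) or \emph{expansion block} (sign $-$) of integer length $L$ is the choice
$$
f'(\alpha)=\pm\kappa\big(\chi(\alpha)-\chi(\alpha-L)\big).
$$
In an expansion block $q$ is constant. In a compression block we allow it to vary smoothly for $\beta\in[0,1]$. A block joins two rest phases, and so has incoming and outgoing profiles. Outgoing profiles are always written in the variable $\alpha-L$. Let $S_\pm$ be the map sending the incoming profile of a solution of \eqref{A} to its outgoing profile.

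We put $I=[-6,-5]$ and denote by $\|\cdot\|_j$ the norm of $W^{j,\infty}(I)$. In this section, positive constants $c,C$ are independent of $\eta$ and $L$, while $C_\eta$ may depend on $\eta$. All statements are made for fixed $\eta$, then $L$ large, and then $q$ sufficiently close to $r$ in $C^3$. We write $o(1)$ for a quantity which can be made arbitrarily small in this way.

\begin{lemma}[Geometry of a block]\label{geom}
Prescribe a smooth positive profile $\sh$, with fixed bounds, at the incoming end of an expansion block or at the outgoing end of a compression block. Then the solution of \eqref{G} is smooth and positive. Its profile at the other end is $e^{2\nu_\pm L}\,\widetilde\sh$, where $c\le\widetilde\sh\le C$ on $I$ and $\|\widetilde\sh\|_2\le C_\eta$.
\end{lemma}

\begin{proof}
Problem \eqref{G} preserves order and strict positivity forward in $\tau$ if $f'\le0$, and backward in $\tau$ if $f'\ge0$. On the two bounded ranges of $\tau$ where the coefficients vary, positive upper and lower bounds change by bounded factors. In between, we compare with the positive solution of Lemma~\ref{rates}. There the $\tau$-derivatives solve the same problem, so they obey the same upper bound. The equations then control the $y$-derivatives.
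\end{proof}

\begin{lemma}[Transmission through a block]\label{trans}
There are nonzero continuous functions $\sa_\pm$ and nonzero locally bounded functions $\ell_\pm$, independent of $\eta$, $L$, and $q$, with
$$
\sa_\pm(\alpha+1)=-r\,\sa_\pm(\alpha),\qquad \ell_\pm(\alpha+1)=-\ell_\pm(\alpha)/r,
$$
and with the following properties. Writing $\ell_\pm(\sa)=\int_I\ell_\pm\,\sa\,d\alpha$, we have, for all profiles $\sa\in W^{2,\infty}_{\rm loc}(\RR)$,
\begin{align}
\|e^{-2\sigma_\pm L}S_\pm\sa-\ell_\pm(\sa)\,\sa_\pm\|_0&\le(C\eta+o(1))\|\sa\|_0,\label{t0}\\
\|e^{-2\sigma_\pm L}S_\pm\sa\|_2&\le C_\eta\|\sa\|_0+o(1)\|\sa\|_2 .\label{t2}
\end{align}
\end{lemma}

\begin{proof}
Cutting at $\tau=2$ and $\tau=2L-2$, we write $S_\pm=T_{\rm out}E_\pm^{L-2}T_{\rm in}$. By Lemma~\ref{rates}, the normalized powers of $E_\pm$ converge in norm to a projection of rank one, uniformly for $q$ near $r$. In the integral form of \eqref{A}, the coefficient $f'$ is integrated in its own variable. By Gronwall's inequality, $T_{\rm in}$ and $T_{\rm out}$ therefore differ by $C\eta+o(1)$, as operators on $L^\infty$, from those of the \emph{sharp block}, in which $\eta=0$ and $q=r$.

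This proves \eqref{t0}, with $\sa_\pm$ the outgoing profile of the leading mode in the sharp block. To identify $\ell_\pm$, let $(h^*,k^*)$ solve \eqref{G} with the axis condition replaced by $h^*=-k^*$. The form $ah^*d\alpha-bk^*d\beta$ is closed and vanishes along both sides of the strip. Take
$$
(h^*,k^*)=e^{-\sigma_\pm\tau}(B_0,\pm A_0)
$$
inside the sharp block, and continue it backward. The integral of the form across the strip is a multiple of \eqref{pair}. Thus $\ell_\pm$ is a nonzero multiple of $h^*$ in the incoming rest phase. The functions $\sa_\pm$ and $\ell_\pm$ are nonzero because both evolutions are invertible.

For \eqref{t2}, note that $T_{\rm in}$ and $T_{\rm out}$ are bounded by $C_\eta$ on solutions of class $W^{2,\infty}$. Between them, split the solution into a multiple of the smooth leading mode, with coefficient at most $C\|\sa\|_0$, and a remainder in the complementary spectral subspace. The first two $\tau$-derivatives of the remainder are solutions in the same subspace. They are thus $o(e^{2\sigma_\pm L})\|\sa\|_2$ at the end of the block, and the equations give the same bound for the $y$-derivatives.
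\end{proof}

The next lemma ensures that the output of an expansion excites the leading mode of the following compression.

\begin{lemma}[Sign property]\label{sign}
There are $\alpha_-\ge10$ and $\alpha_+\le-10$ such that $\sa_-$ has no zero in $(\alpha_-,\alpha_-+1)$, and $\ell_+$ has one strict sign almost everywhere in $(\alpha_+,\alpha_++1)$.
\end{lemma}

\begin{proof}
Such intervals can be shifted by integers, so their location is irrelevant.

Place the end of the sharp expansion block at $0$. For $\beta\le0$ the solution is the leading mode. Hence, for $-1\le\alpha\le0$,
$$
a_0(\alpha):=a(\alpha,0)=e^{\sigma_-\alpha}A_0(-\alpha),\qquad A_0(y)=\cos\xi y+\frac{\xi\sin\xi y}{\sigma_-+\kappa},
$$
with $0<\xi<\pi/2$. Since $A_0$ is positive and concave, $a_0$ is log-concave. For $\beta>0$ we have $a_\beta=0$. Integrating the equation for $b$ from the shock to the axis gives
$$
\sa_-(\alpha+1)=\kappa\int_\alpha^0a_0-r\,a_0(\alpha),\qquad -1\le\alpha\le0 .
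$$
By log-concavity, $a_0(\alpha)^{-1}\int_\alpha^0a_0$ is strictly decreasing. So $\sa_-$ has at most one zero in $[0,1]$, which proves the first claim.

Now consider the sharp compression block, which begins at $0$. For $\alpha\ge0$ the pair $(h^*,k^*)$ is given by the mode. Up to a positive factor,
$$
k_0(\beta):=k^*(0,\beta)=e^{-\sigma_+\beta}\sin\big(\xi(\beta-y_0)\big),\qquad 0\le\beta\le1,
$$
where $\pi/2<\xi<\pi$ and $\xi y_0=\arctan(\xi/(\sigma_++\kappa))$. Thus $k_0>0$ on $(y_0,1]$ and $k_0'>0$ on $[0,y_0]$. For $\alpha<0$, the function $h^*$ depends only on $\alpha$, and the shock condition gives
$$
h^*(\alpha)=r\,k_0(\alpha+1)+r\kappa\int_\alpha^0h^*,\qquad -1<\alpha<0 .
$$
This Volterra equation shows that $h^*>0$ on $[y_0-1,0)$. On $(-1,y_0-1)$ we have $(e^{r\kappa\alpha}h^*)'=re^{r\kappa\alpha}k_0'(\alpha+1)>0$. Hence there is $\alpha_+\in[-1,0)$ such that $h^*<0$ on $(-1,\alpha_+)$ and $h^*>0$ on $(\alpha_+,0)$. The second claim follows from $\ell_+(\alpha+1)=-\ell_+(\alpha)/r$.
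\end{proof}

\subsection{Cycles}

We first fix a relabeling $\varphi_1$ such that
\begin{equation}\label{phi1}
\ell_-(\sa_+\circ\varphi_1)\ne0,\qquad \varphi_1(-10)\ge10 .
\end{equation}
To find one, choose an interval $J$ of length less than $1$ with $\int_J\ell_-\ne0$. Choose $\alpha'$ with $\sa_+(\alpha')\ne0$, and a zero $\alpha''\in(\alpha',\alpha'+1)$ of $\sa_+$. Consider the nondecreasing step function which commutes with integer translations, equals $\alpha'$ on $J$, and equals $\alpha''$ between $J$ and $J+1$. It satisfies the first condition, because the integrand is $1$-periodic, and it is an almost everywhere limit of relabelings. Adding an integer gives the second condition.

Suppose that $p>0$ satisfies
\begin{equation}\label{gain}
\sigma_++\nu_+-p\,(\nu_--\sigma_-)>0 .
\end{equation}
A \emph{cycle} is a compression block of length $L_+=L$ followed by an expansion block of length $L_-=pL+O(1)$. We prescribe the profiles between them by
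$$
\sh^-_{\rm in}(\alpha)=q^{-\alpha},\qquad (\sh^+_{\rm out}\circ\varphi_1)\,\varphi_1'=\sh^-_{\rm in},
$$
and apply Lemma~\ref{geom}. After the relabeling $\varphi_1$, and with matching constant values of $f$ and $q$, the two blocks agree on a common rest phase. They therefore form one smooth positive solution of \eqref{G}. We say that the cycle is in \emph{normalized units} when $f=0$ in its incoming rest phase and $(h,k)$ is scaled so that $\int_I\sh^+_{\rm in}=1$.

To append a further cycle, with normalized incoming profile $\sh_{\rm next}$, we use \eqref{match}:
$$
(\sh^-_{\rm out}\circ\varphi_2)\,\varphi_2'=\lambda\,\sh_{\rm next},\qquad \varphi_2(\alpha_+)=\alpha_- .
$$
The further cycle is multiplied by $\lambda$, and a constant is added to its function $f$. Its labels $[-10,-1]$ lie in the common rest phase. By Lemma~\ref{geom},
\begin{equation}\label{lambda}
c\le\lambda\,e^{2\nu_+L_+-2\nu_-L_-}\le C,\qquad c\le\varphi_2'\le C,\qquad |\varphi_2''|\le C_\eta .
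\end{equation}
A perturbation entering the cycle with profile $\sa$ enters the next one, in the normalized units of the latter, with profile
$$
\sa^\sharp=\lambda^{-1}\Big(S_-\big((S_+\sa)\circ\varphi_1\big)\Big)\circ\varphi_2 .
$$

\begin{proposition}[Amplification in one cycle]\label{cone}
For every sufficiently large $K$ there are $\eta$ and $K'$ with the following property. Given $K''$, let $L$ be large and $q$ close to $r$. If a profile $\sa\in W^{2,\infty}_{\rm loc}(\RR)$ satisfies
$$
\|\sa\|_0\le2K|\ell_+(\sa)|,\qquad \|\sa\|_2\le2K''|\ell_+(\sa)|,
$$
then
$$
|\ell_+(\sa^\sharp)|\ge4|\ell_+(\sa)|,\qquad \|\sa^\sharp\|_0\le\tfrac12K|\ell_+(\sa^\sharp)|,\qquad \|\sa^\sharp\|_2\le K'|\ell_+(\sa^\sharp)| .
$$
\end{proposition}

\begin{proof}
Let $\Lambda=\lambda^{-1}e^{2\sigma_+L_++2\sigma_-L_-}$. By \eqref{gain} and \eqref{lambda}, $\Lambda\to\infty$ with $L$. Lemma~\ref{trans} gives
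\begin{align*}
\|\Lambda^{-1}\sa^\sharp-\ell_+(\sa)\,\ell_-(\sa_+\circ\varphi_1)\;\sa_-\circ\varphi_2\|_0&\le(C\eta+o(1))\|\sa\|_0,\\
\|\Lambda^{-1}\sa^\sharp\|_2&\le C_\eta\|\sa\|_0+o(1)\|\sa\|_2 .
\end{align*}
The product of $\ell_+$ and $\sa_-\circ\varphi_2$ is $1$-periodic and, by Lemma~\ref{sign}, has one sign. By \eqref{lambda}, $\varphi_2$ maps the middle third of $(\alpha_+,\alpha_++1)$ into a fixed compact subset of $(\alpha_-,\alpha_-+1)$. Hence $|\ell_+(\sa_-\circ\varphi_2)|\ge c$.

Choose $\eta$ so that $K\eta$ is small, and recall \eqref{phi1}. For large $L$ we obtain
$$
|\ell_+(\sa^\sharp)|\ge c\Lambda|\ell_+(\sa)|,\quad \|\sa^\sharp\|_0\le C\Lambda|\ell_+(\sa)|,\quad \|\sa^\sharp\|_2\le(2KC_\eta+1)\Lambda|\ell_+(\sa)|,
$$
with $c,C$ independent of $K$. The result follows for $K\ge2C/c$, with $K'=(2KC_\eta+1)/c$.
\end{proof}

\section{Construction of the reference solution}\label{secR}

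We treat Theorem~\ref{thmS} (case S) and Theorem~\ref{thmB} (case B) together.

\subsection{The flow between the shocks}

Take
$$
p=\frac{\nu_++\gamma\kappa}{\nu_-+\gamma\kappa}<1\quad\text{in case S},\qquad p=1\quad\text{in case B}.
$$
By Lemma~\ref{rates}, the left-hand side of \eqref{gain}, divided by $\kappa$, tends to
$$
2-\frac{\gamma^2-1}{2\gamma}\quad\text{in case S},\qquad 3-\gamma\quad\text{in case B}.
$$
These limits are positive exactly when $\gamma<2+\sqrt5$ and $\gamma<3$, respectively. As $\eps^2=(\gamma-1)/(\gamma+1)$, these are the hypotheses of the two theorems. Fix $\kappa$ so that \eqref{gain} holds.

The constants $K,\eta,K',K''$ are chosen in Section~\ref{secC}, independently of $L$. We then fix a large $L$. In the rest of the present section, constants may depend on $L$, but not on $n$, $n_0$, or $\Delta_*$.

We chain together cycles numbered $n\ge n_0$, with cycle $n$ followed by cycle $n-1$. The coefficient is $q=q(\Delta)$, with the following shock strength.
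\begin{itemize}
\item In case B, $\Delta$ is a large constant $\Delta_*$. We write $\Delta_n=\Delta_*$.
\item In case S, $\Delta$ decreases from $n+1$ to $n$, with a fixed smooth shape, as $\beta$ runs through $[0,1]$ in the compression block of cycle $n$. It is constant elsewhere. We write $\Delta_n=n$ and take $n_0$ large.
\end{itemize}
By Lemma~\ref{shock}, $q$ is as close to $r$ as Section~\ref{secL} requires.

The \emph{size} of cycle $n$ is $d_n=e^{-2\gamma f}\int_I\sh$, evaluated in its incoming rest phase. Passing to normalized units amounts to rescaling $\rho$ and dividing $\xx$ by $d_n$. Since $f$ increases by $\kappa(L_+-L_-)$ during a cycle, \eqref{lambda} gives
\begin{equation}\label{size}
\ln(d_{n-1}/d_n)=2(\nu_-+\gamma\kappa)L_--2(\nu_++\gamma\kappa)L_++O(1),
\end{equation}
where the error is bounded independently of $L$.

In case B we take $L_-=L$, so all cycles are alike. Then $f$ is bounded, and $d_n$ decreases geometrically because $\nu_->\nu_+$.

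In case S we put $d_{n_0}=n_0^{-2}$ and choose the cycles for increasing $n$, with $L_-=\lfloor pL\rfloor\pm N$. For a suitable fixed integer $N$, \eqref{size} shows that the two choices give $d_n\le d_{n-1}/2$ and $d_n\ge2d_{n-1}$, with bounded ratios. We make the first choice if $(n-1)^2d_{n-1}>1$, and the second otherwise. Then $d_n$ is comparable to $n^{-2}$. Since $p<1$ and $L$ is large, $s\kappa(L_+-L_-)\ge1$. With a suitable additive constant in $f$, it follows that
\begin{equation}\label{decay}
2sf\le-2n\qquad\text{in cycle }n\quad\text{(case S)}.
\end{equation}

In both cases the cycles are uniformly smooth in normalized units, with $h,k$ uniformly positive, and $\sum d_n<\infty$. Hence $\xx$ has a limit as $n\to\infty$, which we take as the origin. On cycle $n$, the coordinates $X$ and $Y$ are comparable to $\sum_{j\ge n}d_j$. This is comparable to $d_n$ in case B and to $1/n$ in case S. The shock is a smooth increasing graph $Y=\Gamma(X)$, with $0<\Gamma(X)<X$.

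\subsection{The flow ahead of the shock}

\begin{lemma}[Outer flow]\label{outer}
If $\Delta_*$, respectively $n_0$, is large, the flow just constructed is confined by a smooth tame solution $U_+$. This solution is defined within distance $d_n$ of the shock of cycle $n$, where the derivatives of order $j\ge1$ of its Riemann invariants are $O(d_n^{-j})$. Moreover:
\begin{enumerate}
\item In case B, $U_+$ extends smoothly to the region between the shock and the half-line $t=0$, $x>0$. It has bounded Riemann invariants and is constant for large $X$.
\item In case S, $U_+$ is defined for $0<X<X_1$ and $|Y|\le4$, where $X_1<1$. The functions $\rho$, $\HH$, and $1+\eps v$ vanish to infinite order at $X=0$ and $X=X_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{shock}, we must solve
\begin{equation}\label{slow}
\del_Yw_++r^{-1}e^{2\phi_+}\del_Xw_+=0,\qquad \del_Yz_++re^{2\phi_+}\del_Xz_+=0,
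\end{equation}
with the data
$$
w_+=w-\Delta-\eps'R(\Delta),\qquad z_+=z-\Delta+\eps'R(\Delta)\qquad\text{on }Y=\Gamma(X).
$$
These data are constant in the rest phase which ends cycle $n_0$. We continue them by the same constants, and continue $\Gamma$ so that it becomes constant over a distance comparable to $d_{n_0}$. In case B we keep these constants for all larger $X$. In case S we instead reflect the data and $\Gamma$ evenly about a point $X_1/2$ of this flat part, and we number the reflected intervals like their originals. Here $X_1=O(1/n_0)$.

Near the interval belonging to cycle $n$, use the variables
$$
\widetilde X=X/d_n,\qquad \widetilde Y=e^{-2\Delta_n}\,(Y-\Gamma(X))/d_n,
$$
and subtract from $w_+,z_+$ their values at one point of that interval. The data are then bounded in every $C^j$, uniformly in $n$. Since $\phi_+=-\Delta_n+O(1)$, system \eqref{slow} becomes a diagonal evolution system in $\widetilde Y$ with uniformly smooth coefficients. The classical local existence theorem gives a solution, with uniform bounds in every $C^j$, for
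\begin{equation}\label{life}
|Y-\Gamma(X)|\le c\,d_n\,e^{2\Delta_n}.
\end{equation}
For small $c$ it depends only on the data in the neighboring intervals, so the local solutions agree on their overlaps. The bounds on the derivatives follow.

In case B, the range \eqref{life} contains $|Y-\Gamma(X)|\le2X$ when $\Delta_*$ is large. In the flat part the solution is constant, and we extend it by this constant. This proves (1).

In case S, the range \eqref{life} contains $|Y|\le4$ when $n_0$ is large. By \eqref{decay}, on the interval numbered $n$ we have
$$
w_+,\,-z_+\le-n+C,\qquad e^{2\phi_+}\le Ce^{-2n},\qquad \rho_+e^{-2\phi_+}\le Ce^{-cn}.
$$
The last bound uses $R>\Delta$. The first gives tameness. The derivatives of $w_+,z_+$ grow only polynomially in $n$, and $n$ is comparable to $1/\min(X,X_1-X)$. This proves (2).
\end{proof}

In case S we extend $U_+$ by the vacuum outside $0<X<X_1$.

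\section{Nonlinear instability}

We keep $U_+$ fixed and construct other flows confined by it. Bars denote the reference flow of Section~\ref{secR}.

\subsection{The free boundary problem}

Let $\xx_s(\beta)=\xx(\beta-1,\beta)$ be the position of the shock. Its strength is determined by
$\Delta+\eps'R(\Delta)=2sf(\beta-1)-w_+(\xx_s)$, and then $-2sf(\beta)=z_+(\xx_s)+\Delta-\eps'R(\Delta)$.
The conditions on the shock thus take the form
\begin{equation}\label{bc}
f(\beta)=\mathcal H\big(f(\beta-1),\xx_s\big),\qquad h=\mathcal Q\big(f(\beta-1),\xx_s\big)\,k,\qquad \xx_s'=he_1+ke_2 .
\end{equation}
By Lemmas~\ref{shock} and \ref{outer}, in the normalized units of cycle $n$, the functions $\mathcal H$, $\mathcal Q$, $1/\mathcal Q$, and $\HH_+$ are smooth near the reference values, uniformly in $n$.

The \emph{data} of a confined flow on a segment $\beta=\beta_0$ are $f\in W^{1,\infty}(\beta_0-1,\beta_0)$, the function $h(\cdot,\beta_0)\in L^\infty(\beta_0-1,\beta_0)$, and the time at the axis end. They determine $\xx$ on the segment by \eqref{dx}. We call them \emph{compatible} if the first relation in \eqref{bc} holds at $\beta_0$.

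\begin{lemma}[Dependence on the data]\label{wp}
Consider a confined flow for $\beta_0\le\beta\le\beta_1$. All compatible data close to its own determine a unique confined flow on this range. The map from the data to $(f,h,k,\xx)\in W^{1,\infty}\times L^\infty\times L^\infty\times W^{1,\infty}$ is smooth. For the reference flow on one cycle and the adjoining rest phases, in normalized units, the size of the neighborhood and the $C^2$ bounds are independent of $n$.
\end{lemma}

\begin{proof}
Work on a short range $\beta_0\le\beta\le\beta_0+\omega$, and start from a bounded function $k$ which is continuous in $\alpha$. The first equation in \eqref{G} gives $h$ for $\alpha\le\beta_0$. The relations \eqref{bc} then form an ordinary differential equation for $\xx_s$. They give $f$ on $[\beta_0,\beta_0+\omega]$ and the values of $k$ on the shock. In particular
$$
f'(\beta)=\del_f\mathcal H\,f'(\beta-1)+\del_\xx\mathcal H\cdot\xx_s'(\beta)
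$$
is bounded, and $f$ is continuous at $\beta_0$ by compatibility. The axis condition and the first equation in \eqref{G} next give $h$ for $\alpha>\beta_0$. Integrating the second equation from the shock gives a new function $k$.

The old $k$ enters the new one only through integrals over intervals of length at most $\omega$. The map is therefore a contraction on a suitable ball, for $\omega$ small in terms of the bounds on the data. It is composed of integrations, products, and substitutions into smooth functions, all on a fixed domain. Hence it is smooth in the supremum norms, and its fixed point depends smoothly on the data. Finitely many such steps reach $\beta_1$, and all the bounds used are uniform in $n$.
\end{proof}

\subsection{An invariant cone}\label{secC}

Work in the labels and normalized units of cycle $n$, on the segment $\beta=-5$, $\alpha\in I$. There $\bar f=0$ and $\bar h=\sh$, the incoming profile. Near the shock end, $U_+$ is constant, so $\mathcal H$ does not depend on $\xx_s$. A \emph{state} is a small function $g\in W^{1,\infty}(I)$ with
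\begin{equation}\label{comp}
g(-5)=\mathcal H(g(-6)).
\end{equation}
We associate with it the data $f=g$ and $h=j\,\sh$, with the reference time at the axis. The number $j=j(g)$ is chosen so that the energy constant has its reference value.

This choice is possible by the implicit function theorem. Indeed, at $g=0$ and $j=1$, the $j$-derivative of $\Pi$ at the axis end is $(\HH-\HH_+)e_1$. The matrix $\HH-\HH_+$ is symmetric, with kernel spanned by $qe_1+e_2$. The derivative is therefore a nonzero vector orthogonal to $qe_1+e_2$. Its components have opposite signs, so $\del_j(P-Q)\ne0$, uniformly in $n$. Thus $j$ is smooth, with uniform bounds.

A state $g$ for cycle $n$ determines a state $g^\sharp$ for cycle $n-1$ as follows. Solve by Lemma~\ref{wp} up to $\beta=-3$ in the labels of cycle $n-1$. Let $\beta^*$ be the label at which the time on the axis equals $\bar t(-5,-5)$. There is a unique increasing bi-Lipschitz map $\psi:I\to[\beta^*-1,\beta^*]$ for which $h(\psi,\beta^*)\psi'$ is a constant multiple of $\bar h$. We set
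$$
g^\sharp=(f-\bar f)\circ\psi ,
$$
where $\bar f$ is constant on this range. Extended by integer translations, $\psi$ is a Lipschitz relabeling, and the energy constant does not change along a flow. So $g^\sharp$ is a state, and it generates the continuation of the same physical flow.

For $g\in W^{1,\infty}(I)$, let $\sa[g]$ be the unique function on $I$ with
$$
\sa[g]'=\sh\,g,\qquad \sa[g](-5)=-q\,\sa[g](-6),
$$
and put $\mathcal L(g)=|\ell_+(\sa[g])|$. By Lemma~\ref{geom}, the norms $\|g\|_1$ and $\|\sa[g]\|_2$ are equivalent, with constants $C_\eta$ independent of $L$. Define the cone
$$
\mathcal C=\big\{g:\ \|\sa[g]\|_0\le K\mathcal L(g),\quad \|\sa[g]\|_2\le K''\mathcal L(g)\big\}.
$$

The constants are chosen in the following order. Fix a smooth function $\sa^0$, supported in the interior of $I$, with $\ell_+(\sa^0)=1$. Take $K\ge\|\sa^0\|_0$, and then $\eta$ and $K'$, as in Proposition~\ref{cone}. Finally take $K''\ge\|\sa^0\|_2$ with $K''\ge2C_\eta K'$, where $C_\eta$ is the constant in \eqref{high} below.

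\begin{lemma}[Nonlinear amplification]\label{nl}
There is $\delta_0>0$, independent of $n$, such that every state $g\in\mathcal C$ with $\mathcal L(g)\le2\delta_0$ generates a flow through cycle $n$, and
$$
g^\sharp\in\mathcal C,\qquad \mathcal L(g^\sharp)\ge2\mathcal L(g).
$$
\end{lemma}

\begin{proof}
Put $\delta=\mathcal L(g)$, so that $\|g\|_1=O(\delta)$. Here the constants in $O(\cdot)$ may depend on $L$, but not on $n$. Subtracting an affine function of size $O(\delta^2)$ from $g$, we obtain a function $g_0$ which satisfies the linearization of \eqref{comp}. Let $\dot f$ be the derivative of the solution at the reference flow in the direction $g_0$. By Lemma~\ref{wp},
\begin{equation}\label{taylor}
f-\bar f=\dot f+O(\delta^2)\ \text{ in }W^{1,\infty},\qquad \psi=\mathrm{id}+O(\delta)\ \text{ in }W^{1,\infty}(I).
\end{equation}

Lemma~\ref{lin} applies to this derivative. The incoming profile of $(a,b)$ is $\sa=\sa[g_0]$. It belongs to $W^{2,\infty}_{\rm loc}(\RR)$, because $\sa'=\sh\dot f$ on $[-6,-3]$ and $\dot f$ is Lipschitz continuous. For small $\delta$ it satisfies the hypotheses of Proposition~\ref{cone}, and $|\ell_+(\sa)|=\delta+O(\delta^2)$. In the labels of the next cycle, the same lemma gives $(\sa^\sharp)'=\sh_{\rm next}\dot f$.

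By \eqref{taylor}, $\|g^\sharp-\dot f\|_0=O(\delta^2)$ and $\|g^\sharp\|_1\le2\|\dot f\|_{W^{1,\infty}(-7,-4)}+O(\delta^2)$. Therefore
\begin{equation}\label{high}
\|\sa[g^\sharp]-\sa^\sharp\|_0=O(\delta^2),\qquad \|\sa[g^\sharp]\|_2\le C_\eta\|\sa^\sharp\|_2+O(\delta^2).
\end{equation}
The constant $C_\eta$ comes only from \eqref{rest} and the bounds on $\sh_{\rm next}$, so it is independent of $L$. The conclusions of Proposition~\ref{cone} leave a factor $2$ to spare in each of the three required inequalities. This absorbs the errors $O(\delta^2)$ when $\delta_0$ is small.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems~\ref{thmS} and \ref{thmB}]
Fix $\delta\in(0,\delta_0]$ and $N>n_0$. Start in cycle $N$ from
$$
g_N=\omega\,(\sa^0)'/\sh,\qquad \omega\ge0 .
$$
This function vanishes at both ends of $I$, so it is a state for small $\omega$. It lies in $\mathcal C$, and $\mathcal L(g_N)=\omega$. Define $g_{n-1}=g_n^\sharp$ as long as Lemma~\ref{nl} applies.

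The physical flow depends continuously on $\omega$, by Lemma~\ref{wp} applied in one system of labels. Each $\mathcal L(g_n)$ is determined by the physical flow. Indeed, $g_n$ is the difference between $w/(2s)$ and its reference value along the $1$-characteristic from the shock to a fixed point of the axis. Its parametrization is fixed by the form $h\,d\alpha=\sqrt\rho\,e^\phi\,dY$. Thus $\mathcal L(g_n)$ is continuous under uniform convergence of uniformly Lipschitz flows and of their shock curves.

The numbers $\mathcal L(g_n)$ at least double at each step. We may therefore increase $\omega$ from zero until
\begin{equation}\label{final}
\mathcal L(g_{n_0})=\delta,\qquad \mathcal L(g_n)\le2^{n_0-n}\delta\quad(n_0\le n\le N).
\end{equation}

Let $T_0$ be the reference time at the axis end of the segment $\beta=-5$ of cycle $n_0$. The flows extend to $\beta=-3$ in that cycle, so they cover the whole layer up to time $T_0$. By \eqref{final} and Lemma~\ref{wp}, in the normalized units of cycle $n$ they are within $O(2^{n_0-n}\delta)$ of the reference flow. On each fixed cycle, their Riemann invariants and shock speeds are Lipschitz continuous, uniformly in $N$.

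Let $N\to\infty$ along a diagonal subsequence. We obtain, for $0<t\le T_0$, a locally Lipschitz flow between the axis and a shock which issues from the origin. Across this shock it is joined to $U_+$ as in Lemma~\ref{shock}. The limit still satisfies $\mathcal L(g_{n_0})=\delta$, so different values of $\delta$ give different flows before time $T_0$.

Complete each flow by $U_+$ to the right of its shock, and by reflection for $x<0$. In case S, also use $U_+$ for $-1\le t\le0$, $x>0$, and its reflection for $x<0$. The supports of these two pulses do not meet before $t=0$. The result is tame, by Lemma~\ref{outer} and the upper bound on $f$.

The entropy equalities hold where the flow is Lipschitz continuous with $\rho>0$, and the inequalities hold on the two shocks by Lemma~\ref{shock}. The vacuum fronts contribute nothing, because weak entropy pairs vanish there. The origin contributes nothing either, because the pairs are bounded and a cut-off of radius $\omega$ has a gradient of $L^1$ norm $O(\omega)$.

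In case S, the datum is the common value at $t=-1$. By Lemma~\ref{outer}, $\rho_0$ is smooth and compactly supported, and the conservative variables are smooth up to $t=0$. The velocity is smooth on the closed support of each pulse. We extend it through the vacuum to a function in $C_c^\infty(\RR)$ with $\eps|v_0|\le1$. After time $T_0$ we continue each solution by the theorem of LeFloch and Yamazaki. Shifting time by $1$ gives Theorem~\ref{thmS}.

In case B, all the solutions converge boundedly, as $t\to0$ and for $x\ne0$, to the datum given by $U_+$ and its reflection. At time $T_0$, the functions $\ln\rho$ and $\phi$ have bounded variation. For such data, Smoller and Temple (1993) construct a global solution in which these functions remain bounded. It is a limit of the Glimm scheme, and so satisfies all convex entropy inequalities. Continuing by this solution gives Theorem~\ref{thmB}.
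\end{proof}

\begin{proof}[Proof of Corollary~\ref{dense}]
Multiply $\rho_0$ by a smooth function with values in $[0,1]$, equal to $1$ outside the given interval and to $0$ on a subinterval $J$. The new datum lies in the same tame region. Let $U$ be a tame entropy solution for it. The energy flux $\rho\sinh2\phi$ is bounded in modulus by the energy density $\rho(\cosh2\phi+\theta)$. Hence $U$ is the vacuum in the triangle over $J$ bounded by light rays.

Translate and dilate the solutions of Theorem~\ref{thmS} so that, up to the time corresponding to $T$, their densities are supported inside this triangle. Multiply these densities by a small constant, so that their datum lies in the given tame region. Inserting them into $U$ gives a continuum of distinct solutions with one datum on that time interval. The velocity can be interpolated smoothly in the vacuum between the pieces. The theorem of LeFloch and Yamazaki continues each solution for all time.
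\end{proof}

\section*{References}
{\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep1pt}
\item D. Albritton, E. Bru\'e, and M. Colombo (2022), Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, \emph{Ann. of Math.} 196, 415--455.
\item J.D. Bjorken (1983), Highly relativistic nucleus-nucleus collisions: the central rapidity region, \emph{Phys. Rev. D} 27, 140--151.
\item A. Bressan, E. Marconi, and G. Vaidya (2025), Uniqueness domains for $L^\infty$ solutions of $2\times2$ hyperbolic conservation laws, arXiv:2505.00420.
\item G. Chen, C. Faile, and S.G. Krupa (2025), Solutions to conservation laws are H\"older-stable in $L^2$ in the weak-BV setting, arXiv:2507.23645.
\item G. Chen, S.G. Krupa, and A.F. Vasseur (2022), Uniqueness and weak-BV stability for $2\times2$ conservation laws, \emph{Arch. Ration. Mech. Anal.} 246, 299--332.
\item G.-Q. Chen and Y. Li (2004), Relativistic Euler equations for isentropic fluids: stability of Riemann solutions with large oscillation, \emph{Z. Angew. Math. Phys.} 55, 903--926.
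\item G.-Q. Chen and M.R.I. Schrecker (2022), Global entropy solutions and Newtonian limit for the relativistic Euler equations, \emph{Ann. PDE} 8; arXiv:2002.01438.
\item R.M. Chen, A.F. Vasseur, and C. Yu (2024), Non-uniqueness for continuous solutions to 1D hyperbolic systems, arXiv:2407.02927.
\item J. Cheng, C. Faile, and S.G. Krupa (2026), The unique limit of the Glimm--Lax construction for Sobolev data and obstructions to 1-d convex integration, arXiv:2601.01349.
\item R.M. Colombo and N.H. Risebro (1998), Continuous dependence in the large for some equations of gas dynamics, \emph{Comm. Partial Differential Equations} 23, 1693--1718.
\item H. Jia and V. \v Sver\'ak (2015), Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, \emph{J. Funct. Anal.} 268, 3734--3766.
\item I.M. Khalatnikov (1954), Some questions of relativistic hydrodynamics, \emph{Zh. Eksp. Teor. Fiz.} 27, 529.
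\item S.G. Krupa (2026), The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture, arXiv:2609.09353.
\item P.G. LeFloch and M. Yamazaki (2007), Entropy solutions of the Euler equations for isothermal relativistic fluids, \emph{Int. J. Dyn. Syst. Differ. Equ.} 1, 20--37; arXiv:math/0701042.
\item T. Nishida (1968), Global solution for an initial boundary value problem of a quasilinear hyperbolic system, \emph{Proc. Japan Acad.} 44, 642--646.
\item J. Smoller and B. Temple (1993), Global solutions of the relativistic Euler equations, \emph{Comm. Math. Phys.} 156, 67--99.
\item M. Vishik (2018), Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.
\item \emph{Convex integration solutions to the $p$-system with one entropy}, preprint, arXiv:2612.47080.
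\end{list}}

\end{document}
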